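\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\ex{\mathbb E}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\dist{\operatorname{dist}}
\newcommand\HS{\mathrm{HS}}
\newcommand\dd{\,\mathrm d}
\newcommand\eps{\varepsilon}
\newcommand\cN{\mathcal N}
\newcommand\cH{\mathcal H}
\newcommand\vphi{\boldsymbol\varphi}
\newcommand\vg{\boldsymbol g}
\newcommand\vh{\boldsymbol h}
\newcommand\vu{\boldsymbol u}

\title{Gaussian energy fluctuations of minimal surfaces in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

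\begin{document}

\begin{abstract}
We consider a $d$-dimensional elastic surface with $n$ transversal coordinates in a stationary Gaussian potential, known as the harmonic minimal surface in a random environment or the elastic manifold.
For every $d\geq5$, every codimension $n$ and every strength of the disorder we prove that the ground energy satisfies a central limit theorem with a polynomial rate, and that its variance per site converges to a positive limit.
The same holds for the free energy at every temperature, and in all dimensions if a mass is present.
The proof uses neither monotonicity nor decay of correlations.
It rests on the observation that the environment as seen from the surface, together with the elastic force, has a log-concave distribution.
\hfill[MSc:~60K35,~82B44,~60F05]
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

\subsection{Background and motivation}
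Domain walls in impure magnets, flux line lattices and charge density waves share a common description: an elastic surface bends in order to profit from a random potential~\cite{Fisher,HuseHenley,Larkin,MezardParisi}.
The model has two integer parameters, the dimension $d$ of the surface and the number $n$ of directions in which it can move.
For $d=1$ it is the directed polymer, whose energy is expected to have non-Gaussian fluctuations.
Surfaces get stiffer as $d$ grows, and the physics literature places the critical dimension at $d=4$.

To define the model, let $(\eta_v)_{v\in\ZZ^d}$ be independent continuous centred Gaussian fields on $\RR^n$ with covariance
\begin{align*}
\ex[\eta_v(x)\eta_v(y)]=K(x-y).
\end{align*}
A {\em surface} over a finite set $\Lambda\subset\ZZ^d$ is a map $\varphi:\ZZ^d\to\RR^n$ that vanishes outside $\Lambda$.
Given a mass $m\geq0$, its energy is
\begin{align}\label{eqH}
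H_\Lambda(\varphi)=\frac12\sum_{\{v,w\}}|\varphi_v-\varphi_w|^2+\frac m2\sum_{v\in\Lambda}|\varphi_v|^2+\sum_{v\in\Lambda}\eta_v(\varphi_v),
\end{align}
where the first sum ranges over the edges of $\ZZ^d$.
The {\em free energy} at inverse temperature $\beta$ and the {\em ground energy} are
\begin{align}\label{eqF}
F_\Lambda&=-\frac1\beta\log\int_{(\RR^n)^\Lambda}\exp(-\beta H_\Lambda(\varphi))\dd\varphi\quad(0<\beta<\infty),&
F_\Lambda&=\min_\varphi H_\Lambda(\varphi)\quad(\beta=\infty).
\end{align}
The case of main interest is $m=0$ and $\beta=\infty$, where the minimiser is called the {\em harmonic minimal surface in a random environment}.

Dembin, Elboim, Hadas and Peled~\cite{DEHP} confirmed the value of the critical dimension.
They proved for all $n$ that the minimal surface in a short-range environment is delocalised if $d\leq4$ and localised if $d\geq5$, and they bounded the size of the fluctuations of the ground energy.
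This leaves the question of the limiting distribution of the ground energy, which to our knowledge has been open for all $d\geq5$.
Localisation does not answer it.
The Hamiltonian is far from convex, and a surface of bounded height might still choose among several competing states, in which case its energy would resemble a minimum of Gaussians.
We show that the limit is Gaussian throughout the localised regime.

\subsection{Results}
We assume throughout that $K$ is twice continuously differentiable and that $K(0)>0$.
This covers white noise smoothed by a compactly supported Lipschitz function, as well as periodic potentials such as the one with $n=1$ and $K(x)=\cos x$.
There is no smallness assumption on $K$.

\subsubsection{The limiting distribution}
Write $\partial\Lambda$ for the set of sites of $\Lambda$ that have a neighbour outside $\Lambda$, and let $Q_L=\{1,\ldots,L\}^d$.
Moreover, let $W_1$ be the $L^1$-Wasserstein distance and set
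\begin{align*}
X_\Lambda=\frac{F_\Lambda-\ex F_\Lambda}{\sqrt{|\Lambda|}}.
\end{align*}

\begin{theorem}\label{thm_clt}
Suppose that $d\geq5$ or $m>0$.
For any $n\geq1$ and $\beta\in(0,\infty]$ there is $\sigma=\sigma(d,n,m,K,\beta)\in(0,\infty)$ such that along any sequence of finite sets $\Lambda\subset\ZZ^d$ with $|\partial\Lambda|/|\Lambda|\to0$ we have
\begin{align*}
\frac{\Var F_\Lambda}{|\Lambda|}&\to\sigma^2&&\mbox{and}& X_\Lambda&\to\cN(0,\sigma^2)\quad\mbox{in distribution}.
\end{align*}
Furthermore, there is $C=C(d,n,m,K,\beta)$ such that for all $L\geq2$,
\begin{align}\label{eqrate}
W_1\big(X_{Q_L},\cN(0,\sigma^2)\big)\leq CL^{-d/(2d+2)}\sqrt{\log L}.
\end{align}
\end{theorem}

For $w\in\RR^n$ let $X_\Lambda(w)$ be the value of $X_\Lambda$ in the translated environment $(\eta_v(\,\cdot+w))_v$.
If $m=0$, this amounts to attaching the boundary of the surface at height $w$.
The field $w\mapsto X_\Lambda(w)$ plays the role of the renormalised potential in the functional renormalisation group~\cite{LeDoussal}.

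\begin{corollary}\label{cor_field}
Under the assumptions of Theorem~\ref{thm_clt} the finite-dimensional distributions of $(X_\Lambda(w))_{w\in\RR^n}$ converge to those of a centred stationary Gaussian field.
\end{corollary}

\subsubsection{Dependence on the elastic energy}
Behind these results is an inequality that has nothing to do with the lattice.
For any finite set $\Lambda$ and any symmetric positive definite $\Lambda\times\Lambda$-matrix $A$ let
\begin{align*}
H_A(\varphi)=\frac12\sum_{v,w\in\Lambda}A_{vw}\,\varphi_v\cdot\varphi_w+\sum_{v\in\Lambda}\eta_v(\varphi_v),
\end{align*}
and define $F_A$ as in~\eqref{eqF}.
Put $\kappa=-\Delta K(0)$.

\begin{theorem}\label{thm_lip}
There is an absolute constant $C_0$ such that for all $\beta\in(0,\infty]$ and all symmetric positive definite $A,A'$ of operator norm at most $a$,
\begin{align*}
\Var(F_A-F_{A'})\leq C_0\,n\,(\kappa+a/\beta)^2\sum_{v,w\in\Lambda}\big(A^{-1}-A'^{-1}\big)_{vw}^2.
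\end{align*}
\end{theorem}

To interpret the bound, replace the potentials by random linear functions $\eta_v(x)=\xi_v\cdot x$ with independent standard Gaussian vectors $\xi_v$, following Larkin~\cite{Larkin}.
The ground energy then equals $-\frac12\sum_{v,w}(A^{-1})_{vw}\,\xi_v\cdot\xi_w$, and $\Var(F_A-F_{A'})$ is a constant multiple of the sum in Theorem~\ref{thm_lip}.
Thus, the centred energy of the non-convex model reacts to a change of the elastic matrix no more strongly than that of the linear model does.

\subsection{Notation}\label{sec_notation}
We write $x\cdot y$ and $|x|$ for the Euclidean inner product and norm in any dimension, and $\partial_y$ for the derivative in direction $y$.
A $\Lambda\times\Lambda$-matrix $D$ acts on $(\RR^n)^\Lambda$ by acting on each of the $n$ components.
Its operator norm is $\|D\|$, and $\|D\|_\HS^2=\sum_{v,w\in\Lambda}D_{vw}^2$.
For a random vector $Z$ we let $\|Z\|_p=(\ex|Z|^p)^{1/p}$.

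Let $A_\Lambda$ be the matrix with diagonal entries $2d+m$, entries $-1$ for pairs of adjacent sites of $\Lambda$, and zeros elsewhere.
Then $H_\Lambda=H_{A_\Lambda}$ and $\|A_\Lambda\|\leq4d+m$.
By Bochner's theorem there is a finite measure $\rho$ on $\RR^n$ such that
\begin{align}\label{eqrho}
K(x)&=\int\cos(k\cdot x)\dd\rho(k),& K(0)&=\rho(\RR^n),&\kappa&=\int|k|^2\dd\rho(k).
\end{align}

The symbol $C_0$ stands for absolute constants.
The symbols $C,c$ stand for positive constants that depend only on $d,n,m,K(0)$ and on upper bounds for $\kappa$ and $1/\beta$.
Their values may change from line to line.

\section{Overview}\label{sec_overview}

\noindent
We prove Theorem~\ref{thm_clt} by cutting $\Lambda$ into cubes and comparing $F_\Lambda$ with the sum of their independent energies.
At first sight this looks hopeless.
A single cut through $Q_L$ should change the energy by an amount of order $L^{d-1}$, whereas the fluctuations that we are after have order $L^{d/2}$.
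However, only the {\em fluctuations} of the error matter.
The usual way of bounding them is the Gaussian Poincar\'e inequality for the environment.
But this requires the surfaces before and after the cut to be close at most sites, which we have no reason to expect at strong disorder.

Instead, we prove a Poincar\'e inequality for a different random vector, which we introduce in Section~\ref{sec_frame}.
In Section~\ref{sec_change} we deduce Theorem~\ref{thm_lip}, and in Section~\ref{sec_cut} we carry out the cutting argument.
Section~\ref{sec_discussion} discusses related work.

\subsection{The environment as seen from the surface}\label{sec_frame}
Call the model {\em regular} if $\beta<\infty$ and the measure $\rho$ from~\eqref{eqrho} has finite support.
We prove the basic estimates for regular models; Lemma~\ref{lem_approx} below transfers them to the general case.
The statements of this subsection are proved in Section~\ref{sec_lip}.

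Thus, suppose that $\rho=\sum_{j=1}^J\rho_j\delta_{k_j}$ and define $b:\RR^n\to\RR^{2J}$ by
\begin{align*}
b(x)=\big(\sqrt{\rho_j}\cos(k_j\cdot x),\ \sqrt{\rho_j}\sin(k_j\cdot x)\big)_{1\leq j\leq J}.
\end{align*}
Then
\begin{align}\label{eqb}
b(x)\cdot b(y)&=K(x-y),&\sum_{i=1}^n|\partial_ib(x)|^2&=\kappa,& b(x+y)&=R(x)b(y),
\end{align}
where $R(x)$ rotates the $j$th coordinate plane by the angle $k_j\cdot x$.
Hence, we may take $\eta_v(x)=\vg_v\cdot b(x)$ for a standard Gaussian vector $\vg=(\vg_v)_{v\in\Lambda}\in(\RR^{2J})^\Lambda$.

Fix a symmetric positive definite matrix $A$.
Given $\vg$, draw a surface $\vphi$ from the Gibbs measure, whose density is proportional to $\exp(-\beta H_A)$.
Expectations and variances refer to the joint distribution of $(\vg,\vphi)$.
Define
\begin{align*}
\vh_v&=R(\vphi_v)^\top\vg_v,&\vu&=A\vphi.
\end{align*}
By~\eqref{eqb} we have $\eta_v(\vphi_v+x)=\vh_v\cdot b(x)$.
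So $\vh$ describes the environment in coordinates that are centred on the surface, while $-\vu$ is the elastic force on the surface.
Finally, let
\begin{align}
\cH_{h,u}(\psi)&=\frac12\psi\cdot A\psi+u\cdot\psi+\sum_{v\in\Lambda}h_v\cdot\big(b(\psi_v)-b(0)\big),\label{eqcH}\\
V(h,u)&=\frac12|h|^2+\log\int_{(\RR^n)^\Lambda}\exp\big(-\beta\cH_{h,u}(\psi)\big)\dd\psi.\label{eqV}
\end{align}

\begin{proposition}\label{prop_convex}
For a regular model the function $V$ is convex, and $(\vh,\vu)$ has a density proportional to $\exp(-V)$.
Moreover, $\ex[\vu]=0$ and $\ex[\nabla\eta_v(\vphi_v)]=0$ for all $v\in\Lambda$.
\end{proposition}

In other words, however rugged the Gibbs measure of a given environment may be, averaging over the environment produces a log-concave distribution.
The term $|h|^2/2$ makes $V$ strongly convex in $h$.
The convexity in $u$ is less obvious, and we extract it by an integration by parts.
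The outcome is the following inequality, in which
\begin{align*}
\gamma=\kappa+\|A\|/\beta.
\end{align*}

\begin{proposition}\label{prop_poincare}
For a regular model and any polynomial $S=S(h,u)$ we have
\begin{align*}
\Var S(\vh,\vu)\leq2\|\nabla_hS(\vh,\vu)\|_2^2+C_0\gamma\sum_{v\in\Lambda}\|\nabla_{u_v}S(\vh,\vu)\|_4^2.
\end{align*}
\end{proposition}

The constant involves neither $|\Lambda|$ nor the least eigenvalue of $A$, and it stays bounded as $\beta\to\infty$.
As a result, linear and quadratic functions of $\vu$ fluctuate no more than if $\vu$ had independent Gaussian entries of variance $C_0\gamma$.

\begin{corollary}\label{cor_forms}
For a regular model, any $f\in(\RR^n)^\Lambda$ and any symmetric $\Lambda\times\Lambda$-matrix $D$ we have
\begin{align*}
\ex[(f\cdot\vu)^2]&\leq C_0\gamma|f|^2,&\Var(\vu\cdot D\vu)&\leq C_0n\gamma^2\|D\|_\HS^2.
\end{align*}
\end{corollary}

\subsection{Changing the elastic energy}\label{sec_change}
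Quadratic forms in $\vu$ are the derivatives of the free energy with respect to $A^{-1}$.
We therefore interpolate between the inverses of the two matrices.

\begin{proof}[Proof of Theorem~\ref{thm_lip}]
By Lemma~\ref{lem_approx} we may assume that the model is regular.
Let $D=A'^{-1}-A^{-1}$ and
\begin{align*}
A_s=\big((1-s)A^{-1}+sA'^{-1}\big)^{-1}\qquad(0\leq s\leq1).
\end{align*}
All eigenvalues of $A_s^{-1}$ are at least $1/a$, so $\|A_s\|\leq a$.
Write $\vu_s$ for the vector $\vu$ associated with $A_s$.
Since $\frac{\mathrm d}{\mathrm ds}A_s=-A_sDA_s$, differentiating under the integral sign gives
\begin{align*}
\frac{\mathrm d}{\mathrm ds}F_{A_s}=-\frac12\ex[\vu_s\cdot D\vu_s\mid\vg].
\end{align*}
Conditional expectation does not increase the variance.
Hence, by Corollary~\ref{cor_forms} this derivative is bounded in $L^2$ uniformly in $s$, and its variance is at most $C_0n(\kappa+a/\beta)^2\|D\|_\HS^2$.
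To finish, subtract the mean, integrate over $s\in[0,1]$ and apply Minkowski's inequality.
\end{proof}

\subsection{Cutting into blocks}\label{sec_cut}
We return to $\ZZ^d$.
The matrix $A_\Lambda^{-1}$ is a Green function, and the massless Green function of $\ZZ^d$ is square summable precisely if $d\geq5$.
This is how the dimension enters the next two propositions, which we prove in Section~\ref{sec_clt}.

\begin{proposition}\label{prop_cut}
Suppose that $d\geq5$ or $m>0$.
For any partition of a finite set $\Lambda\subset\ZZ^d$ into sets $B_1,\ldots,B_k$ we have
\begin{align*}
\Var\Big(F_\Lambda-\sum_{i=1}^kF_{B_i}\Big)\leq C\sum_{i=1}^k\sum_{v\in B_i}\frac1{\dist(v,\ZZ^d\setminus B_i)}.
\end{align*}
\end{proposition}

\begin{proposition}\label{prop_moments}
Suppose that $d\geq5$ or $m>0$.
Then $c\leq\|X_\Lambda\|_2\leq\|X_\Lambda\|_3\leq C$ for all finite $\emptyset\neq\Lambda\subset\ZZ^d$.
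\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_clt}]
Let $s_\ell=\|X_{Q_\ell}\|_2$ and $\delta_\ell=\sqrt{\log(2\ell)/\ell}$.
Suppose that $\Lambda$ contains disjoint translates $B_1,\ldots,B_M$ of $Q_\ell$, with $M\geq1$, and that the remaining set $B_0$ has size $\eps|\Lambda|$.
The random variables $X_{B_1},\ldots,X_{B_M}$ are independent copies of $X_{Q_\ell}$.
Put $Y=M^{-1/2}\sum_{i=1}^MX_{B_i}$.

Apply Proposition~\ref{prop_cut} to this partition.
Each cube contributes at most $C\ell^{d-1}\log(2\ell)$ to the right-hand side, and $B_0$ contributes at most $C|B_0|$.
In addition, $\Var F_{B_0}\leq C|B_0|$ by Proposition~\ref{prop_moments}.
Thus, $\|X_\Lambda-\sqrt{1-\eps}\,Y\|_2\leq C(\delta_\ell+\sqrt\eps)$.
Since $\|Y\|_2=s_\ell\leq C$, we obtain
\begin{align}\label{eqblock}
\|X_\Lambda-Y\|_2\leq C(\delta_\ell+\sqrt\eps).
\end{align}

Now fix $\ell$ and use all the cubes $Q_\ell+\ell z$, $z\in\ZZ^d$, that are contained in $\Lambda$.
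Any other such cube that meets $\Lambda$ contains a site of $\partial\Lambda$, whence $\eps\leq\ell^d|\partial\Lambda|/|\Lambda|$.
Along a sequence with $|\partial\Lambda|/|\Lambda|\to0$ we therefore have $\eps\to0$ and $M\to\infty$, and \eqref{eqblock} yields
\begin{align}\label{eqcauchy}
\limsup\big|\,\|X_\Lambda\|_2-s_\ell\big|\leq C\delta_\ell.
\end{align}
Applied to the cubes $\Lambda=Q_L$, this shows that $(s_L)_L$ converges to some $\sigma$ and that $|s_\ell-\sigma|\leq C\delta_\ell$.
Proposition~\ref{prop_moments} ensures that $0<\sigma<\infty$.
Letting $\ell\to\infty$ in~\eqref{eqcauchy}, we get $\|X_\Lambda\|_2\to\sigma$ along every such sequence.

Next, Lemma~\ref{lem_BE} and Proposition~\ref{prop_moments} give $W_1(Y,\cN(0,s_\ell^2))\leq CM^{-1/2}$.
Together with~\eqref{eqblock} and $|s_\ell-\sigma|\leq C\delta_\ell$ this implies
\begin{align}\label{eqW1}
W_1\big(X_\Lambda,\cN(0,\sigma^2)\big)\leq C\big(\delta_\ell+\sqrt\eps+M^{-1/2}\big).
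\end{align}
Taking the limit along the sequence and then letting $\ell\to\infty$ proves the convergence in distribution.

Finally, for $\Lambda=Q_L$ let $k=\lceil L^{1/(d+1)}\rceil$ and $\ell=\lfloor L/k\rfloor\geq L/(2k)$.
Then $Q_L$ contains $M=k^d$ disjoint translates of $Q_\ell$, and $\eps=1-(k\ell/L)^d\leq dk/L$.
Substituting these values into~\eqref{eqW1} gives~\eqref{eqrate}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_field}]
Consider a finite linear combination $\bar X_\Lambda=\sum_jt_jX_\Lambda(w_j)$.
By stationarity \eqref{eqblock} holds in each of the translated environments.
Hence,
\begin{align*}
\Big\|\bar X_\Lambda-M^{-1/2}\sum_{i=1}^M\bar X_{B_i}\Big\|_2\leq C(\delta_\ell+\sqrt\eps)\sum_j|t_j|,
\end{align*}
and the $\bar X_{B_i}$ are independent copies of $\bar X_{Q_\ell}$.
As above, it follows that $\|\bar X_\Lambda\|_2$ converges.
Applying the classical central limit theorem for fixed $\ell$ and then letting $\ell\to\infty$, we see that $\bar X_\Lambda$ has a centred, possibly degenerate, Gaussian limit.
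The Cram\'er--Wold theorem gives joint convergence, and the limit inherits stationarity from the environment.
\end{proof}

\subsection{Discussion}\label{sec_discussion}
The closest prior work is that of Dembin, Elboim, Hadas and Peled~\cite{DEHP}, whose results also cover non-Gaussian environments.
Their main tool is the fact that translating each $\eta_v$ by a deterministic vector preserves the law of the environment and changes the elastic energy by an affine function of the surface.
Physicists call this the statistical tilt symmetry~\cite{SVBO}.
Proposition~\ref{prop_convex} uses the same algebraic identity, but with the random surface itself as the translation.
We have not found the resulting log-concavity in the literature.
Differentiating the free energy with respect to $A^{-1}$, as we do in Section~\ref{sec_change}, is the idea behind Polchinski's renormalisation group equation~\cite{Polchinski}.

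More is known in two special cases.
For linear potentials and a quadratic elastic energy everything is explicit, and Dario, Harel and Peled~\cite{DHP} studied linear potentials with more general interactions.
In the limit $n\to\infty$ with $m>0$, Ben Arous, Bourgade and McKenna~\cite{BBM} computed the annealed complexity of the landscape, and Ben Arous and Kivimae~\cite{BK} the leading order of the free energy.
In that limit M\'ezard and Parisi~\cite{MezardParisi} had predicted replica symmetry breaking.
Our argument is indifferent to whether this occurs for finite $n$.

Regarding other disordered systems, Wehr and Aizenman~\cite{WA} bounded the variance of extensive quantities from below by adding up single-site contributions.
The lower bound in Proposition~\ref{prop_moments} follows that idea.
Aizenman and Wehr~\cite{AW} obtained Gaussian limits for the contribution that the disorder inside a box makes to the free energy of a much larger system.
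Central limit theorems for the entire free energy at low temperature have relied on additional structure.
Chatterjee's theorem for the random field Ising model~\cite{Chatterjee} uses the FKG inequality.
Chen, Dey and Panchenko~\cite{CDP} treat mixed $p$-spin models by pinning down the overlap between two systems with correlated disorder, which draws on the Parisi formula.
In the present model the FKG inequality is in general available only for $n=1$, and no formula for the free energy is known.

Our results have clear limits.
They do not cover massless surfaces of dimension $d\leq4$, where Theorem~\ref{thm_lip} remains true but is too weak.
They need the environment to be Gaussian, because Proposition~\ref{prop_convex} relies on a distribution that is both stationary and log-concave.
Finally, we centre $F_\Lambda$ at its mean, we have no closed expression for $\sigma$, and we do not determine the scaling limit of the surface itself.

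\section{Preliminaries}\label{sec_pre}

\subsection{Log-concave distributions}
A random vector is {\em log-concave} if it has a density $\exp(-V)$ with $V$ convex.
Such a vector has finite moments of all orders.

\begin{theorem}[{Brascamp--Lieb~\cite[Theorem~4.1]{BL}}]\label{thm_BL}
Suppose that $Z$ has a density proportional to $\exp(-V)$ on a Euclidean space, where $V$ is twice continuously differentiable with a positive definite Hessian.
Then for any continuously differentiable $S$ with $\ex[S(Z)^2]<\infty$,
\begin{align*}
\Var S(Z)\leq\ex\big[\nabla S(Z)\cdot(\nabla^2V(Z))^{-1}\nabla S(Z)\big].
\end{align*}
\end{theorem}

\begin{lemma}[{Borell; see~\cite[Theorem~2.4.6]{BGVV}}]\label{lem_Borell}
If $Z$ is log-concave, then $\|f\cdot Z\|_4\leq C_0\|f\cdot Z\|_2$ for every vector $f$.
\end{lemma}

\subsection{Normal approximation}
We use the $L^1$ version of the Berry--Esseen theorem.

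\begin{lemma}[{see~\cite{Goldstein}}]\label{lem_BE}
If $Z_1,\ldots,Z_M$ are independent and identically distributed with mean zero and variance $s^2>0$, then
\begin{align*}
W_1\Big(M^{-1/2}\sum_{i=1}^MZ_i,\ \cN(0,s^2)\Big)\leq\frac{\ex|Z_1|^3}{s^2\sqrt M}.
\end{align*}
\end{lemma}

\subsection{Approximation by regular models}
Let
\begin{align}\label{eqU}
U_v=\sup_{x\in\RR^n}\frac{|\eta_v(x)|}{1+|x|}.
\end{align}

\begin{lemma}\label{lem_approx}
Fix symmetric positive definite $\Lambda\times\Lambda$-matrices $A,A'$.
\begin{enumerate}[(i)]
\item For every $p\geq1$ the norm $\|U_v\|_p$ is bounded in terms of $p,n$ and upper bounds for $K(0)$ and $\kappa$.
\item There are finitely supported measures $\rho^{(j)}$ of total mass $K(0)$ with $\int|k|^2\dd\rho^{(j)}(k)\leq\kappa$ that have the following property.
For every $\beta<\infty$ the pair $(F_A,F_{A'})$ associated with $\rho^{(j)}$ converges to the one associated with $\rho$ as $j\to\infty$, in distribution and with all moments.
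\item As $\beta\to\infty$, the free energy $F_A$ converges to $\min H_A$ in $L^p$ for every $p<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eqrho} we have $\ex[\eta_v(x)^2]=K(0)$ and $\ex[(\eta_v(x)-\eta_v(y))^2]\leq\kappa|x-y|^2$.
Since the field is Gaussian, the Kolmogorov--Chentsov theorem bounds the $p$th moment of its $\frac12$-H\"older norm on any unit cube in terms of $p,n$ and upper bounds for $K(0)$ and $\kappa$.
Summing over the cubes $z+[0,1]^n$, $z\in\ZZ^n$, with weights $(1+|z|)^{-p}$ proves~(i) for $p>n$, and hence for all $p$.

Let $T=1+\sum_{v\in\Lambda}U_v^2$.
There is a number $C_A$ that depends only on $A$ such that
\begin{align}\label{eqgrowth}
\frac14\varphi\cdot A\varphi-C_AT\leq H_A(\varphi)\leq\frac34\varphi\cdot A\varphi+C_AT\qquad\mbox{for all }\varphi.
\end{align}
Consequently, $|F_A|$ is at most a constant multiple of $T$, uniformly for $\beta$ bounded away from zero.
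By~(i) it therefore suffices to prove convergence in distribution in~(ii) and almost sure convergence in~(iii).
The latter follows from Laplace's method, because $H_A$ is continuous and satisfies~\eqref{eqgrowth}.

For~(ii) let $\rho^{(j)}$ be the image of $\rho$ under the map that rounds each coordinate towards zero into the set $j^{-1}\ZZ\cap[-j,j]$.
This preserves the total mass and does not increase $|k|$.
The corresponding covariances converge pointwise to $K$.
Since the H\"older bounds above hold uniformly in $j$, the fields converge in distribution in the topology of locally uniform convergence.
If we restrict the integral in~\eqref{eqF} to $|\varphi|\leq r$, then $F_A$ and $F_{A'}$ become continuous functions of the fields in this topology.
By~\eqref{eqgrowth} the error caused by the restriction tends to zero as $r\to\infty$, uniformly on any event $\{T\leq t\}$.
As $T$ is tight uniformly in $j$, assertion~(ii) follows.
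\end{proof}

Thus, it is enough to prove Theorem~\ref{thm_lip} and Proposition~\ref{prop_moments} for regular models, with constants as specified in Section~\ref{sec_notation}.
The general case follows by letting $j\to\infty$ and then, for the ground energy, $\beta\to\infty$.

\section{Proof of Theorem~\ref{thm_lip}}\label{sec_lip}

\noindent
It remains to prove the three statements of Section~\ref{sec_frame}.
The model is regular throughout this section.

\subsection{Proof of Proposition~\ref{prop_convex}}
By the definition of the Gibbs measure, the density of $(\vg,\vphi)$ at $(g,\varphi)$ is proportional to
\begin{align}\label{eqdensity}
\exp(-|g|^2/2)\left(\int\exp\big(-\beta(H_A(\varphi+\psi)-H_A(\varphi))\big)\dd\psi\right)^{-1}.
\end{align}
Substitute $h_v=R(\varphi_v)^\top g_v$ and $u=A\varphi$.
For fixed $\varphi$ the map $g\mapsto h$ is a rotation, and the map $\varphi\mapsto u$ is linear and invertible.
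Hence, $(g,\varphi)\mapsto(h,u)$ is a bijection with constant Jacobian determinant, and $|h|=|g|$.
Furthermore, \eqref{eqb} gives $g_v\cdot b(\varphi_v+\psi_v)=h_v\cdot b(\psi_v)$, so that
\begin{align}\label{eqshift}
H_A(\varphi+\psi)-H_A(\varphi)=\cH_{h,u}(\psi).
\end{align}
Thus, \eqref{eqdensity} equals $\exp(-V(h,u))$.
For every $\psi$ the expression~\eqref{eqcH} is affine in $(h,u)$.
Therefore, $V$ is convex by H\"older's inequality.

In particular, $\vu$ and $\partial_i\eta_v(\vphi_v)=\vh_v\cdot\partial_ib(0)$ are integrable.
Because $K$ is even, replacing every $\eta_v(x)$ by $\eta_v(-x)$ and $\vphi$ by $-\vphi$ preserves the joint distribution of the environment and the surface.
This operation changes the signs of $\vu$ and $\nabla\eta_v(\vphi_v)$, so both have mean zero.

\subsection{Proof of Proposition~\ref{prop_poincare}}
To apply Theorem~\ref{thm_BL} we need an upper bound on the inverse of the Hessian of $V$.
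Fix $(h,u)$ and let $\nu=\nu_{h,u}$ be the probability measure on $(\RR^n)^\Lambda$ with density proportional to $\exp(-\beta\cH_{h,u})$.
We write $\nu[\,\cdot\,]$ for integrals with respect to $\nu$ and abbreviate $\cH=\cH_{h,u}$.
Moreover, let $\tilde\eta_v(x)=h_v\cdot b(x)$ and
\begin{align*}
\omega_v(h,u)=2\gamma+\nu\big[|\nabla\tilde\eta_v(\psi_v)|^2\big].
\end{align*}
Since $b$ and its derivatives are bounded, $\nu$ has Gaussian tails and $V$ is smooth.
For any smooth $f$ that grows at most polynomially together with its gradient, integration by parts gives
\begin{align}\label{eqibp}
\nu[\partial_yf]=\beta\,\nu[f\,\partial_y\cH]\qquad(y\in(\RR^n)^\Lambda).
\end{align}

\begin{lemma}\label{lem_force}
For all $y\in(\RR^n)^\Lambda$ we have $\nu[\partial_y\cH]=0$ and
\begin{align*}
\nu\big[(\partial_y\cH)^2\big]\leq\sum_{v\in\Lambda}\Big(\frac{2\|A\|}\beta+\nu\big[|\nabla\tilde\eta_v(\psi_v)|^2\big]\Big)|y_v|^2.
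\end{align*}
\end{lemma}
\begin{proof}
The first assertion is~\eqref{eqibp} with $f=1$.
The choice $f=\partial_y\cH$ yields
\begin{align}\label{eqforce1}
\beta\,\nu\big[(\partial_y\cH)^2\big]=\nu[\partial_y^2\cH]=y\cdot Ay+\sum_{v\in\Lambda}\nu\big[y_v\cdot\nabla^2\tilde\eta_v(\psi_v)y_v\big].
\end{align}
Now fix $v$ and let $z$ be the vector that agrees with $y$ at $v$ and vanishes elsewhere.
Then $\partial_z\cH=\theta+\chi$, where
\begin{align*}
\theta&=y_v\cdot\nabla\tilde\eta_v(\psi_v),&\chi&=y_v\cdot(u+A\psi)_v.
\end{align*}
Applying~\eqref{eqibp} in direction $z$ to $f=\theta-\chi$, we find
\begin{align}\label{eqforce2}
\nu\big[y_v\cdot\nabla^2\tilde\eta_v(\psi_v)y_v\big]-A_{vv}|y_v|^2=\beta\,\nu[\theta^2-\chi^2]\leq\beta\,|y_v|^2\,\nu\big[|\nabla\tilde\eta_v(\psi_v)|^2\big].
\end{align}
Since $y\cdot Ay\leq\|A\||y|^2$ and $A_{vv}\leq\|A\|$, the lemma follows by inserting~\eqref{eqforce2} into~\eqref{eqforce1}.
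\end{proof}

The next step is an inequality of Cram\'er--Rao type.

\begin{lemma}\label{lem_hessian}
The matrix $\nabla^2V(h,u)$ is positive definite, and for all $p\in(\RR^{2J})^\Lambda$ and $y\in(\RR^n)^\Lambda$,
\begin{align*}
(p,y)\cdot\big(\nabla^2V(h,u)\big)^{-1}(p,y)\leq2|p|^2+\sum_{v\in\Lambda}\omega_v(h,u)|y_v|^2.
\end{align*}
\end{lemma}
\begin{proof}
Consider a direction $(\dot h,\dot u)\neq0$ and let $f(\psi)=\dot u\cdot\psi+\sum_v\dot h_v\cdot b(\psi_v)$.
By~\eqref{eqcH}--\eqref{eqV} the second derivative of $V$ in this direction equals
\begin{align*}
q=|\dot h|^2+\beta^2\Var_\nu(f).
\end{align*}
If $\dot h=0$, then $f$ is a non-zero linear function and has positive variance.
Hence, $q>0$ in any case.

Define $\zeta\in(\RR^{2J})^\Lambda$ by $\zeta_v=\sum_{i=1}^ny_{v,i}\,\nu[\partial_ib(\psi_v)]$.
Then $|\zeta|^2\leq\kappa|y|^2$ by~\eqref{eqb}, and $\nu[\partial_yf]=\dot u\cdot y+\dot h\cdot\zeta$.
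Therefore, \eqref{eqibp} and the identity $\nu[\partial_y\cH]=0$ show that
\begin{align*}
p\cdot\dot h+y\cdot\dot u=(p-\zeta)\cdot\dot h+\beta\Cov_\nu(f,\partial_y\cH).
\end{align*}
By the Cauchy--Schwarz inequality and Lemma~\ref{lem_force},
\begin{align*}
\frac{(p\cdot\dot h+y\cdot\dot u)^2}q\leq|p-\zeta|^2+\nu\big[(\partial_y\cH)^2\big]
\leq2|p|^2+2\kappa|y|^2+\nu\big[(\partial_y\cH)^2\big]\leq2|p|^2+\sum_{v\in\Lambda}\omega_v(h,u)|y_v|^2.
\end{align*}
The supremum of the left-hand side over $(\dot h,\dot u)\neq0$ is $(p,y)\cdot(\nabla^2V(h,u))^{-1}(p,y)$.
\end{proof}

Proposition~\ref{prop_convex}, Theorem~\ref{thm_BL} and Lemma~\ref{lem_hessian} imply that for every polynomial $S$,
\begin{align}\label{eqweighted}
\Var S(\vh,\vu)\leq2\|\nabla_hS(\vh,\vu)\|_2^2+\sum_{v\in\Lambda}\ex\big[\omega_v(\vh,\vu)\,|\nabla_{u_v}S(\vh,\vu)|^2\big].
\end{align}
The weights do not appear if $S$ depends on $h$ only.
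This special case suffices to bound the weights themselves.

\begin{lemma}\label{lem_weights}
We have $\|\omega_v(\vh,\vu)\|_2\leq C_0\gamma$ for all $v\in\Lambda$.
\end{lemma}
\begin{proof}
The random variable $\partial_i\eta_v(\vphi_v)=\vh_v\cdot\partial_ib(0)$ is linear in $\vh$ and has mean zero by Proposition~\ref{prop_convex}.
Thus, \eqref{eqweighted} bounds its second moment by $2|\partial_ib(0)|^2$.
Lemma~\ref{lem_Borell} and~\eqref{eqb} then give
\begin{align}\label{eqgrad}
\|\nabla\eta_v(\vphi_v)\|_4^2\leq\sum_{i=1}^n\|\partial_i\eta_v(\vphi_v)\|_4^2\leq C_0\kappa.
\end{align}
By~\eqref{eqshift} the measure $\nu_{\vh,\vu}$ is the Gibbs measure translated by $-\vphi$.
Hence,
\begin{align*}
\omega_v(\vh,\vu)=2\gamma+\ex\big[|\nabla\eta_v(\vphi_v)|^2\mid\vg\big].
\end{align*}
The assertion follows from~\eqref{eqgrad} and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_poincare}]
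Apply the Cauchy--Schwarz inequality to each term of the sum in~\eqref{eqweighted} and use Lemma~\ref{lem_weights}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor_forms}}
Since $\ex[\vu]=0$, the first inequality is Proposition~\ref{prop_poincare} for $S=f\cdot u$.
For the second one take $S=u\cdot Du$, so that $\nabla_{u_v}S=2(Du)_v$.
Each of the $n$ components of $(D\vu)_v$ is a linear function of the log-concave vector $(\vh,\vu)$.
Hence, Lemma~\ref{lem_Borell} and the first inequality yield
\begin{align*}
\|(D\vu)_v\|_4^2\leq\sum_{i=1}^n\|(D\vu)_{v,i}\|_4^2\leq C_0n\gamma\sum_{w\in\Lambda}D_{vw}^2.
\end{align*}
Summing over $v$ and applying Proposition~\ref{prop_poincare} once more, we obtain $\Var(\vu\cdot D\vu)\leq C_0n\gamma^2\|D\|_\HS^2$.

\section{Proof of Theorem~\ref{thm_clt}}\label{sec_clt}

\noindent
It remains to prove the two propositions of Section~\ref{sec_cut}.
From now on $d\geq5$ or $m>0$.

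\subsection{Proof of Proposition~\ref{prop_cut}}
For $B\subseteq\ZZ^d$ and $v,w\in\ZZ^d$ let
\begin{align*}
G_B(v,w)=\sum_{k\geq0}\frac{\#\{\mbox{walks of length $k$ from $v$ to $w$ that stay in $B$}\}}{(2d+m)^{k+1}},
\end{align*}
and write $G=G_{\ZZ^d}$.
The function $G_B$ is symmetric, increases with $B$ and vanishes outside $B\times B$.
For finite $B$ the Neumann series shows that its restriction to $B\times B$ is $A_B^{-1}$.

\begin{lemma}\label{lem_green}
We have $\sum_{w\in\ZZ^d}G(v,w)^2\leq C$.
Moreover, if $B$ is finite and $v\in B$, then
\begin{align*}
\sum_{w\in\ZZ^d}\big(G(v,w)-G_B(v,w)\big)^2\leq\frac C{\dist(v,\ZZ^d\setminus B)}.
\end{align*}
\end{lemma}
\begin{proof}
We first note that
\begin{align}\label{eqgreen}
G(v,w)\leq C(1+|v-w|)^{-(d+1)/2}.
\end{align}
Indeed, if $m>0$, then $G(v,w)\leq m^{-1}(2d/(2d+m))^{|v-w|}$.
If $m=0$, then $G(v,w)\leq C(1+|v-w|)^{2-d}$ by~\cite[Theorem~4.3.1]{LL}, and $d-2\geq(d+1)/2$ because $d\geq5$.
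The first assertion follows from~\eqref{eqgreen}.

Let $r=\dist(v,\ZZ^d\setminus B)\geq1$.
The difference $G(w,v)-G_B(w,v)$ accounts for the walks from $w$ to $v$ that visit $\ZZ^d\setminus B$.
Split such a walk at its first site $z\notin B$, possibly $z=w$.
Give an initial segment of length $k$ the weight $(2d+m)^{-k}$, which is at most its probability under simple random walk.
These weights add up to at most one, whence
\begin{align*}
0\leq G(w,v)-G_B(w,v)\leq\min\Big\{G(w,v),\ \sup_{z\notin B}G(z,v)\Big\}\leq C\max\{|v-w|,r\}^{-(d+1)/2}.
\end{align*}
Since $\sum_{w\in\ZZ^d}\max\{|v-w|,r\}^{-d-1}\leq C/r$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_cut}]
Let $A=A_\Lambda$ and let $A'$ be the block diagonal matrix with blocks $A_{B_1},\ldots,A_{B_k}$.
Both matrices have norm at most $4d+m$, and $F_{A'}=\sum_iF_{B_i}$.
For $v\in B_i$ and $w\in\Lambda$ we have
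\begin{align*}
0\leq(A^{-1}-A'^{-1})_{vw}=G_\Lambda(v,w)-G_{B_i}(v,w)\leq G(v,w)-G_{B_i}(v,w).
\end{align*}
Now combine Theorem~\ref{thm_lip} with Lemma~\ref{lem_green}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_moments}}
By Lemma~\ref{lem_approx} we may assume that the model is regular.
We use the notation of Section~\ref{sec_frame} with $A=A_\Lambda$.
The gradient of $F_\Lambda$ with respect to $\vg_v$ is $\ex[b(\vphi_v)\mid\vg]$, which has norm at most $\sqrt{K(0)}$.
Hence, $X_\Lambda$ is a $\sqrt{K(0)}$-Lipschitz function of $\vg$, and Gaussian concentration gives $\|X_\Lambda\|_3\leq C$.

For the lower bound we show that a deep potential well at a single site lowers the expected free energy noticeably.
For $t>0$ let
\begin{align*}
Z_v=\exp\big(-t\eta_v(0)-t^2K(0)/2\big).
\end{align*}

\begin{lemma}\label{lem_well}
There is $0<t\leq C$, independent of $\Lambda$ and $v$, such that $\Cov(F_\Lambda,Z_v)\leq-1$ for all $v\in\Lambda$.
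\end{lemma}
\begin{proof}
Let $F^*$ be the free energy of $H^*(\varphi)=H_\Lambda(\varphi)-tK(\varphi_v)$.
By~\eqref{eqb} this Hamiltonian results from replacing $\vg_v$ by $\vg_v-tb(0)$.
The law of the shifted vector has density $Z_v$ with respect to that of $\vg_v$, so
\begin{align}\label{eqcov}
\Cov(F_\Lambda,Z_v)=\ex[F^*-F_\Lambda].
\end{align}

For $0<\eps<1$ obtain $\varphi^\eps$ from $\varphi$ by multiplying $\varphi_v$ by $\eps$ and leaving the other sites unchanged.
Substituting $\varphi^\eps$ for $\varphi$ in the integral that defines $F^*$, we get
\begin{align*}
\exp\big(-\beta(F^*-F_\Lambda)\big)=\eps^n\,\ex\big[\exp\big(-\beta(H^*(\vphi^\eps)-H_\Lambda(\vphi))\big)\mid\vg\big].
\end{align*}
Thus, by Jensen's inequality,
\begin{align}\label{eqjensen}
\ex[F^*-F_\Lambda]\leq\frac n\beta\log\frac1\eps+\ex\big[H^*(\vphi^\eps)-H_\Lambda(\vphi)\big].
\end{align}
Now \eqref{eqrho} implies $K(x)\geq K(0)-\kappa|x|^2/2$.
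Expanding the quadratic form and recalling~\eqref{eqU}, we therefore find
\begin{align}\label{eqcost}
H^*(\vphi^\eps)-H_\Lambda(\vphi)\leq|\vphi_v||\vu_v|+\frac{2d+m}2|\vphi_v|^2+2U_v(1+|\vphi_v|)-t\Big(K(0)-\frac{\kappa\eps^2}2|\vphi_v|^2\Big).
\end{align}
Since $\vphi=A_\Lambda^{-1}\vu$, Corollary~\ref{cor_forms} and Lemma~\ref{lem_green} show that
\begin{align*}
\ex|\vu_v|^2&\leq C,&\ex|\vphi_v|^2&\leq C\sum_{w\in\Lambda}G_\Lambda(v,w)^2\leq C,
\end{align*}
while $\ex[U_v^2]\leq C$ by Lemma~\ref{lem_approx}~(i).
Choose a constant $\eps\geq c$ so small that $\kappa\eps^2\,\ex|\vphi_v|^2\leq K(0)$.
Then \eqref{eqcov}--\eqref{eqcost} give $\Cov(F_\Lambda,Z_v)\leq C-tK(0)/2$, which is at most $-1$ once the constant $t$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_moments}]
The upper bound was established above.
The random variables $(Z_v)_{v\in\Lambda}$ are independent, and each has variance at most $\exp(t^2K(0))\leq C$.
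Hence, Lemma~\ref{lem_well} and the Cauchy--Schwarz inequality give
\begin{align*}
|\Lambda|^2\leq\Cov\Big(F_\Lambda,\sum_{v\in\Lambda}Z_v\Big)^2\leq C|\Lambda|\Var F_\Lambda.
\end{align*}
In other words, $\|X_\Lambda\|_2\geq c$.
\end{proof}

\end{document}
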